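\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hs}{{\mathbb H}^3}
\newcommand{\chat}{\widehat{\CC}}
\newcommand{\del}{\partial}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\eproof{$\Box$ \medskip}

\begin{document}

\title{\bf \Large The gradient flow of renormalized volume pinches compressing disks in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that along the Weil-Petersson gradient flow of renormalized volume, the shortest compressible curve on the boundary of a convex co-compact hyperbolic 3-manifold shrinks at a universal rate. If its initial length is $m$, the flow pinches a system of compressing disks by time $(m+1)/6$, and the factor $1/6$ is sharp. This proves the compressible case of a conjecture of Bridgeman, Brock and Bromberg. Restarted at its singular times, the flow cuts any such manifold into pieces with incompressible boundary. The main tool is a sharp bound on the Schwarzian derivative of a univalent map of an annulus.
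\end{abstract}

\section{Introduction}
The conformal boundary $X$ of a convex co-compact hyperbolic 3-manifold $M$ has a natural projective structure, whose Schwarzian derivative is a holomorphic quadratic differential $\phi$ on $X$. This quadratic differential is the derivative of the {\em renormalized volume} $V_R$ \cite{ZT,TT,KS}. Bridgeman, Brock and Bromberg \cite{BBB1,BBB2} proposed using the Weil-Petersson gradient flow of $-V_R$ to deform $M$ to a canonical structure, or else to break it into canonical pieces, much as Ricci flow does for closed manifolds.

If the boundary is incompressible, Nehari's theorem bounds $\phi$ and the flow exists for all time. The $L^2$-bounds for drilling of Bridgeman and Bromberg \cite{BB} are used in \cite{BBB2} to locate the places where the flow is slow, and Bridgeman, Bromberg and Vargas Pallete \cite{BBV} proved that for an acylindrical manifold it converges to the structure with totally geodesic convex core boundary. For other manifolds it is conjectured in \cite[Section 1.3]{BBB2} that the flow finds the obstruction to such a structure: at some time the boundary of a compressing disk or an essential annulus is short on $X$. The conjecture allows the flow to be restarted when it limits to a cusped manifold.

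We prove this conjecture for all manifolds with compressible boundary, with no restarting and with an explicit bound on the time. In this setting $\phi$ is unbounded and $V_R$ is not bounded below. The work of Bridgeman-Canary \cite{BC}, Schlenker-Witten \cite{SW} and Cremaschi-Giovannini \cite{CG} describes $V_R$ and $\phi$ when a compressible curve is already short. The problem is to show that a long one becomes short.

Throughout, $N$ is a compact orientable 3-manifold with non-empty boundary, other than a ball or a solid torus, whose interior has a convex co-compact hyperbolic structure. Each $X\in\Teich(\del N)$ is the conformal boundary of such a structure. A {\em flow line} is a path $X_t$ whose velocity is the Beltrami differential $-\bar\phi/\rho$, where $\rho$ is the hyperbolic metric, and $M_t$ is the corresponding 3-manifold. An essential closed curve on $\del N$ is {\em compressible} if it is null-homotopic in $N$. Let $m(X)$ be the least hyperbolic length of a compressible curve.

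\begin{theorem}\label{main}
Suppose that $\del N$ is compressible. Then every maximal flow line is defined on an interval $(-\infty,T)$ with
$$T\le \frac{m(X_0)+1}{6}.$$
The function $m(X_t)$ decreases at rate at least $11/2$ and tends to $0$ as $t\to T$. No bound of the form $T\le c\,m(X_0)+C$ with $c<1/6$ holds for the handlebody of genus two.
\end{theorem}

The constants do not depend on $N$ or on the genus of its boundary. In particular, a flow line exists for all time if and only if $\del N$ is incompressible. We also describe the singularity.

\begin{theorem}\label{singularity}
In the setting of Theorem \ref{main}, $X_t$ converges as $t\to T$ to a noded surface $X_T$ in the Weil-Petersson completion. The pinched curves $\gamma_1,\dots,\gamma_k$ bound disjoint disks in $N$, and
$$\ell_{\gamma_i}(X_t)\sim 2\pi\sqrt{T-t},\qquad V_R(M_t)\sim-\frac{k\pi^2}{2\sqrt{T-t}}.$$
Let $N'$ be a component of $N$ cut along these disks, other than a ball or a solid torus. Then the covers of $M_t$ corresponding to $\pi_1(N')$ converge to the convex co-compact structure on $N'$ whose conformal boundary is the corresponding part of $X_T$ with its punctures filled in.
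\end{theorem}

There is therefore a canonical {\em flow with surgery}: at time $T$ discard the balls and solid tori, and continue with the limiting structures on the other pieces.

\begin{cor}\label{surgery}
After a finite time and at most $|\chi(\del N)|/2$ surgeries, all the remaining pieces have incompressible boundary. Their fundamental groups are the non-cyclic factors in the Grushko decomposition of $\pi_1(N)$. In particular, every Schottky manifold becomes extinct in finite time.
\end{cor}

Theorem \ref{main} also shows that, unlike the usual systole, $m$ has no topological critical points.

\begin{cor}\label{product}
If $\del N$ is compressible and $L>0$, there is a homeomorphism $\Teich(\del N)\to m^{-1}(L)\times(0,\infty)$ whose second coordinate is $m$. In particular the sets $\{m<L\}$, $\{m=L\}$ and $\{m>L\}$ are contractible.
\end{cor}

For small $L$ the set $\{m<L\}$ has the homotopy type of the disk complex, whose contractibility is a theorem of McCullough \cite{McC}.

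All of this rests on the following analogue of Nehari's theorem for annuli.

\begin{theorem}\label{ring}
Let $f$ be a univalent map from $\{r<|z|<1\}$ to $\chat$, and let $c$ be the coefficient of $z^{-2}$ in the Laurent series of its Schwarzian derivative. Then
$$\Re c\le 12\sum_{n=1}^\infty\frac{n\,r^{2n}}{1-r^{2n}}.$$
Equality is attained for every $r\in(0,1)$.
\end{theorem}

This inequality also gives information when the boundary is incompressible. We call a map of an annulus into $(N,\del N)$ {\em essential} if it is $\pi_1$-injective and is not homotopic, relative to its boundary, into $\del N$.

\begin{theorem}\label{cylinders}
If $\del N$ is incompressible and the closed curves $\alpha$ and $\beta$ cobound an essential annulus, then $\ell_\alpha(X_t)+\ell_\beta(X_t)$ is non-increasing along every flow line.
\end{theorem}

For a quasifuchsian manifold this applies to the two copies of every closed curve on the surface.

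\begin{theorem}\label{short}
For all $0<\epsilon<B$ there are $\delta,t_0>0$, depending only on $\epsilon$ and $B$, with the following property. If $\del N$ is incompressible and an essential closed curve $\gamma$ has length at most $B$ on $X_0$ and at most $\delta$ in $M_0$, then $\ell_\gamma(X_t)\le\epsilon$ for some $t\in[0,t_0]$.
\end{theorem}

It is asked in \cite[Section 1.3]{BBB2} whether the curves that are short in $M_0$ are the ones that become short along the flow. Theorem \ref{short} is only a partial answer, as it assumes a bound on the initial length. We also do not discuss here which essential annuli are pinched.

\medskip

The plan of the proof is borrowed from the finite extinction theorems for Ricci flow \cite{Per,CM}, in which the size of a topologically essential object is shown to decrease at a definite rate. Along our flow a closed geodesic on $X$ shrinks at a rate equal to the integral of $\Re\phi$ over it. The shortest compressible geodesic lifts to the core of a very wide embedded annulus in the sphere, and Theorem \ref{ring} shows that the integral is almost $6$ or more. There is no room for loss here. The lower bound is a sum of terms of the order of the length, which cancel, so the sharp form of Theorem \ref{ring} is needed.

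To prove Theorem \ref{ring} we first use Lavrentiev's inequality to reduce to maps that preserve a circle. For these the coefficient $c$ is a weighted sum over the singular values of a Grunsky operator. The area theorem restricts this operator, and we bound the sum by applying the three lines theorem to its exterior powers.

\section{Background}
We write $\Sigma_a=\{\zeta=x+iy : |y|<a\}$. The Schwarzian derivative
$$Sf=\left(\frac{f''}{f'}\right)'-\frac12\left(\frac{f''}{f'}\right)^2$$
satisfies $S(f\circ g)=(Sf\circ g)(g')^2+Sg$ and $S(e^{c\zeta})=-c^2/2$. We will also use the expansion
\begin{equation}\label{twopoint}
\frac{f'(z+w)f'(z-w)(2w)^2}{(f(z+w)-f(z-w))^2}=1+\frac{(2w)^2}{6}Sf(z)+O(w^4).
\end{equation}

\subsubsection*{The flow}
Let $M=\Hs/\Gamma$ be a convex co-compact structure on $N$, with domain of discontinuity $\Omega$ and conformal boundary $X=\Omega/\Gamma$. The Schwarzian derivatives of the universal covering maps from the unit disk to the components of $\Omega$ descend to the quadratic differential $\phi$. Its pointwise norm is $\|\phi\|=|\phi|/\rho$, and $\|\phi\|_p$ is the $L^p$-norm of this function for hyperbolic area. The variational formula \cite{ZT,TT,KS}, in the form given in \cite[Theorem 1.1]{BBB2}, is $dV_R(\mu)=\Re\int_X\phi\mu$. Thus $-\bar\phi/\rho$ is the negative Weil-Petersson gradient of $V_R$. It is a smooth vector field on $\Teich(\del N)$, and along its flow
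\begin{equation}\label{dissipation}
\frac{d}{dt}V_R(M_t)=-\|\phi\|_2^2.
\end{equation}

Let $R(z)$ be the injectivity radius of $\Omega$ at $z$. Nehari's theorem, applied on the embedded disk of this radius, gives the bound of Kra and Maskit \cite{KM}:
\begin{equation}\label{KM}
\|\phi(z)\|\le\frac32\coth^2(R(z)/2).
\end{equation}
The closed geodesics in $\Omega$ are the lifts of the compressible closed geodesics on $X$. As $X$ is compact, every essential loop in $\Omega$ is homotopic to one of them, so $R\ge m(X)/2$. The speed of a flow line in the Teichm\"uller metric is at most $\|\phi\|_\infty$, and this metric is complete. Hence {\em a flow line can be continued, in either direction, for as long as $m$ is bounded away from zero}.

\subsubsection*{Periods}
Let $\gamma$ be a closed geodesic of length $\ell$ on $X$. Give $\Sigma_{\pi/2}$ its hyperbolic metric $|d\zeta|^2/\cos^2y$, in which the distance $w$ to the real axis satisfies $\sinh w=\tan|y|$. Let $F$ be a universal covering map from $\Sigma_{\pi/2}$ to a component of $\Omega$ that takes the real axis to a lift of $\gamma$. Since $e^\zeta$ maps the strip to a half-plane,
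$$\phi=\left(SF+\tfrac12\right)d\zeta^2.$$
The {\em period} of $\phi$ on $\gamma$ is
$$J(\gamma)=\Re\int_0^\ell\left(SF(x)+\tfrac12\right)dx.$$
Note that $|J(\gamma)|\le\ell\sup_\gamma\|\phi\|$.

\begin{lemma}\label{derivative}
Along a flow line, $\frac{d}{dt}\ell_\gamma(X_t)=-J(\gamma)$.
\end{lemma}

{\bf Proof:} Gardiner's formula \cite{Gar} states that
$$d\ell_\gamma(\mu)=\frac2\pi\Re\int_{-\pi/2}^{\pi/2}\int_0^\ell\mu\,dx\,dy,$$
where $\mu$ is lifted to the strip. In our case $\mu=-\overline{(SF+1/2)}\cos^2y$. By Cauchy's theorem the integral of $SF+1/2$ over a period is independent of $y$, and the integral of $\cos^2y$ is $\pi/2$. \eproof

\section{A Nehari type bound for annuli}
For a $2\pi$-periodic function $u$ let $\langle u\rangle$ be its mean over the real axis. In Theorem \ref{ring} set $r=e^{-2\tau}$, $z=\sqrt r\,e^{i\theta}$ and $F(\theta)=f(z)$. Then $SF=1/2-z^2Sf$, so the inequality takes the following form.

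\begin{theorem}\label{cylinder_form}
If $F\colon\Sigma_\tau/2\pi\Z\to\chat$ is univalent then
$$\Re\langle SF\rangle\ge\frac12-12\sum_{n=1}^\infty\frac{n}{e^{4\tau n}-1}.$$
\end{theorem}

\subsection{Reduction to circle maps}
Call $h$ a {\em circle map of height $\tau$} if it is an analytic, orientation preserving diffeomorphism from $\R/2\pi\Z$ to the unit circle that extends to a univalent map from $\{0<\Im\theta<\tau\}/2\pi\Z$ into the unit disk. The Schwarzian derivative of a circle map is real on the real axis.

\begin{lemma}\label{reduction}
For $F$ as in Theorem \ref{cylinder_form} there are circle maps $h_1,h_2$ of height $\tau$ with $2\Re\langle SF\rangle\ge\langle Sh_1\rangle+\langle Sh_2\rangle$.
\end{lemma}

{\bf Proof:} The analytic Jordan curve $F(\R)$ bounds two disks $D_+$ and $D_-$, containing the images of the upper and lower halves of the cylinder. Let $h_\pm$ be $F$ followed by a Riemann map from $D_\pm$ to the unit disk. These maps extend by reflection across the real axis, and $h_1(\theta)=h_+(\theta)$ and $h_2(\theta)=h_-(-\theta)$ are circle maps of height $\tau$.

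Fix $\theta\in\R$ and normalize so that $F(\theta)\ne\infty$. Let $Q_f$ be the left side of \eqref{twopoint} with $z=\theta$ and $w=i\epsilon$. By the reflection principle $|Q_{h_\pm}|^{1/2}$ is the value of $2\epsilon|h_\pm'|/(1-|h_\pm|^2)$ at $\theta\pm i\epsilon$. The conformal radius of $D_\pm$ at $F(\theta\pm i\epsilon)$ is therefore
$$2\epsilon\,|F'(\theta\pm i\epsilon)|\,|Q_{h_\pm}|^{-1/2}.$$
Lavrentiev's inequality \cite{Lav} says that the product of the conformal radii of two disjoint simply connected domains, at finite points $p$ and $q$, is at most $|p-q|^2$. Here it gives $|Q_F|^2\le|Q_{h_+}Q_{h_-}|$. Since $\log|Q_f|=-\frac23\epsilon^2\Re Sf(\theta)+O(\epsilon^4)$, we get
$$2\Re SF(\theta)\ge Sh_+(\theta)+Sh_-(\theta).$$
Now take the mean. \eproof

\subsection{The mean Schwarzian as a trace}
Let $H$ be the Hilbert space of functions on $\R/2\pi\Z$, modulo constants, with norm $\|u\|^2=\sum|n||\hat u(n)|^2$. It splits as $H_+\oplus H_-$ according to the sign of $n$. Let $K$ be the operator $Ke^{in\theta}=|n|e^{in\theta}$. On each of $H_\pm$ it has the simple eigenvalues $1,2,3,\dots$.

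Fix a circle map $h$ of height $\tau$. We regard $U\in H_+$ as a holomorphic function on the unit disk and write $U\circ h=AU+BU$ with $AU\in H_+$ and $BU\in H_-$. Composition with a diffeomorphism of the circle is a bounded symplectic automorphism of $H$. As a consequence (see \cite{NS}), $A$ is invertible, $A^*A-B^*B=1$, and the {\em Grunsky operator} $Z=BA^{-1}$ has norm less than one and is symmetric, meaning that $Z^*\bar u=\overline{Zu}$. The next lemma is a form of the classical Grunsky inequality.

\begin{lemma}\label{area}
We have $Z=e^{-\tau K}We^{-\tau K}$ for an operator $W\colon H_+\to H_-$ with $\|W\|\le1$.
\end{lemma}

{\bf Proof:} Let $U$ be a polynomial, let $u=U\circ h$ and let $0<s<\tau$. The image under $h$ of $\{\Im\theta=s\}$ is a positively oriented Jordan curve. By Stokes' theorem the integral of $|U'|^2$ over its interior is $\pi\sum n|\hat u(n)|^2e^{-2ns}$. As this is non-negative,
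$$\|e^{sK}Zv\|\le\|e^{-sK}v\|$$
for $v=AU$. Such $v$ are dense in $H_+$, so by Fatou's lemma the inequality holds for all $v\in H_+$, and then also for $s=\tau$. Hence $e^{-\tau K}v\mapsto e^{\tau K}Zv$ extends to a contraction $W$. \eproof

In particular $Z$ is compact. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its non-zero singular values, with orthonormal singular vectors $u_j\in H_+$ and $v_j\in H_-$, so that $Zu_j=\lambda_jv_j$ and $Z^*v_j=\lambda_ju_j$. These vectors are in the range of $e^{-\tau K}$, so we can define
$$\kappa_j=(Ku_j,u_j)+(Kv_j,v_j),\qquad x_j=-\log\lambda_j>0.$$
The following identity is familiar from the oscillator representation of the diffeomorphism group \cite{Seg}, where it gives the energy of the image of the vacuum. We include a direct proof.

\begin{lemma}\label{trace}
$$\langle Sh\rangle=\frac12-6\sum_j\frac{\kappa_j}{e^{2x_j}-1}.$$
\end{lemma}

{\bf Proof:} We compute $E=\tr(K^{1/2}BB^*K^{1/2})$ in two ways. From $A^*(1-Z^*Z)A=1$ we get $BB^*=Z(1-Z^*Z)^{-1}Z^*$, so
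$$E=\sum_j\frac{\lambda_j^2}{1-\lambda_j^2}(Kv_j,v_j).$$
Complex conjugation commutes with $K$ and intertwines $ZZ^*$ with $Z^*Z$, so the same formula holds with $u_j$ in place of $v_j$. Thus $2E=\sum\kappa_j/(e^{2x_j}-1)$.

Using instead the orthonormal basis $z^k/\sqrt k$ of $H_+$, we have
$$E=\sum_{n\ge1}n^2c_n,\qquad c_n=\sum_{k\ge1}\frac1k\left|\widehat{h^k}(-n)\right|^2.$$
The number $c_n$ is the Fourier coefficient of $e^{-in\theta}e^{in\sigma}$ in the square integrable function $-\log(1-h(\theta)\overline{h(\sigma)})$ on the torus. For $h=e^{i\theta}$ this coefficient vanishes. Write $h=e^{i\psi}$. The difference between the functions for $h$ and for $e^{i\theta}$ is, up to adding functions of one variable, the smooth function
$$G(\theta,\sigma)=-\log\frac{\sin((\psi(\theta)-\psi(\sigma))/2)}{\sin((\theta-\sigma)/2)}.$$
Since $G$ is symmetric, $c_n$ is its coefficient of both $e^{-in\theta}e^{in\sigma}$ and $e^{in\theta}e^{-in\sigma}$. The mean of $\del_\theta\del_\sigma G$ over the diagonal is therefore $2E$. By \eqref{twopoint}, on the diagonal $\del_\theta\del_\sigma G=-(Sh-1/2)/6$. Hence $\langle Sh\rangle=1/2-12E$. \eproof

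\subsection{Bounding the trace}
The use of exterior powers in the next proof is a standard device in the theory of log-majorization; see \cite{AH}.

\begin{lemma}\label{majorization}
For every $n$ not exceeding the rank of $Z$,
$$\sum_{j=1}^n2\tau j\ \le\ \sum_{j=1}^n\tau\kappa_j\ \le\ \sum_{j=1}^nx_j.$$
\end{lemma}

{\bf Proof:} The trace of $K$ on an $n$-dimensional subspace of $H_+$ or $H_-$ is at least $1+\cdots+n$. This is the first inequality.

For the second let $Z(s)=e^{-sK}We^{-sK}$, a holomorphic family of contractions on the half-plane $\Re s>0$ with $Z(\tau)=Z$. Let $p(s)$ be the norm of its $n$-th exterior power. Since $e^{iyK}$ is unitary, $p(s)$ depends only on $\Re s$. By the three lines theorem $\log p$ is convex on $(0,\infty)$. As $\log p\le0$, for $0<\epsilon<\tau$ we have
$$\log p(\tau-\epsilon)\le(1-\epsilon/\tau)\log p(\tau)=\log p(\tau)+\frac\epsilon\tau\sum_{j=1}^nx_j.$$
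On the other hand $Z'(\tau)=-(KZ+ZK)$, so $(Z'(\tau)u_j,v_j)=-\lambda_j\kappa_j$ and
$$p(\tau-\epsilon)\ge\left|\det\big((Z(\tau-\epsilon)u_i,v_j)\big)_{i,j\le n}\right|=p(\tau)\Big(1+\epsilon\sum_{j=1}^n\kappa_j+O(\epsilon^2)\Big).$$
Compare the two estimates and let $\epsilon\to0$. \eproof

{\bf Proof of Theorems \ref{cylinder_form} and \ref{ring}:} We use twice the following consequence of summation by parts: if all the partial sums of $a_j$ are non-negative, and $w_j$ is non-negative and non-increasing, then all the partial sums of $a_jw_j$ are non-negative.

Let $g(x)=x/(e^{2x}-1)$, which is convex and decreasing on $(0,\infty)$. Taking $a_j=x_j-\tau\kappa_j$ and $w_j=1/(e^{2x_j}-1)$, Lemma \ref{majorization} gives
$$\tau\sum_j\frac{\kappa_j}{e^{2x_j}-1}\le\sum_jg(x_j).$$
By convexity $g(2\tau j)-g(x_j)\ge-g'(x_j)(x_j-2\tau j)$. Taking $a_j=x_j-2\tau j$ and $w_j=-g'(x_j)$ we get
$$\sum_jg(x_j)\le\sum_{j=1}^\infty g(2\tau j)=2\tau\sum_{j=1}^\infty\frac{j}{e^{4\tau j}-1}.$$
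With Lemma \ref{trace} this proves the inequality for circle maps, and Lemma \ref{reduction} gives the general case.

The lower bound in Theorem \ref{cylinder_form} is $E_2(e^{-4\tau})/2$, where $E_2(q)=1-24\sum nq^n/(1-q^n)$ is the Eisenstein series. Let $\wp$ be the Weierstrass function with periods $2\pi$ and $4i\tau$. It is univalent on $\{0<\Im\theta<2\tau\}/2\pi\Z$ and satisfies $S\wp(\theta)=-6\wp(2\theta)$. The mean of $\wp$ on a horizontal line without poles is $-E_2(e^{-4\tau})/12$. So $F(\theta)=\wp(\theta+i\tau)$ gives equality. \eproof

We will apply the theorem in the following form.

\begin{cor}\label{usable}
Let $F\colon\Sigma_a/\ell\Z\to\chat$ be univalent and let $b=\pi/(2a)$. Then
$$\Re\int_0^\ell\left(SF(x)+\frac{b^2}2\right)dx\ge6b.$$
\end{cor}

{\bf Proof:} Rescale by $\theta=2\pi\zeta/\ell$ and put $s=4\tau=8\pi a/\ell$. Theorem \ref{cylinder_form} gives $\Re\int_0^\ell SF\,dx\ge(2\pi^2/\ell)E_2(e^{-s})$. By the transformation law of $E_2$,
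$$E_2(e^{-s})=\frac{12}s-\frac{4\pi^2}{s^2}E_2\left(e^{-4\pi^2/s}\right)\ge\frac{12}s-\frac{4\pi^2}{s^2}.$$
Multiplying by $2\pi^2/\ell$ gives $6b-b^2\ell/2$. \eproof

\section{Periods of the Schwarzian}
\subsection{The shortest compressible curve}
If the whole annular cover of a compressible geodesic embedded in $\Omega$, Corollary \ref{usable} with $b=1$ would bound its period below by $6$. For the shortest one, enough of the cover embeds.

\begin{prop}\label{systole}
If $\gamma$ is a compressible geodesic of length $\ell=m(X)$ then
$$J(\gamma)\ge6-e(\ell),\qquad\mbox{where}\quad e(\ell)=\max(\ell-5,0)\,\exp(-\ell/4)<\frac12.$$
\end{prop}

{\bf Proof:} Lift $\gamma$ to a closed geodesic in $\Omega$, again called $\gamma$. It is simple, since otherwise it would contain a shorter geodesic loop, and geodesic loops are essential. Let $w$ be the largest half-width of an embedded open collar about $\gamma$ in $\Omega$. We claim that
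\begin{equation}\label{collar}
\sinh w\ge\frac{\cosh(\ell/2)}{\sinh(\ell/4)}.
\end{equation}
If $w$ is finite, there is a geodesic arc of length $2w$ that meets $\gamma$ only at its endpoints and is orthogonal to it there. Since $\Omega$ is planar, $\gamma$ separates, so both ends of the arc are on the same side of $\gamma$. Close up the arc with a segment of $\gamma$ of length $s\le\ell/2$. The resulting loop has two geodesic sides, so it is essential, and it turns through two right angles in the same direction. Multiplying the corresponding matrices, its holonomy in $\mathsf{PSL}_2(\R)$ has trace $\pm2\sinh(w)\sinh(s/2)$. Its geodesic representative has length at least $\ell$, so $\sinh(w)\sinh(s/2)\ge\cosh(\ell/2)$. This proves \eqref{collar}.

The covering map $F$ therefore descends to a univalent map on $\Sigma_a/\ell\Z$, where $a=\pi/2-\eta$ and
$$\eta\le\tan\eta=\frac{\sinh(\ell/4)}{\cosh(\ell/2)}\le\min\left(\frac1{2\sqrt2},\ \exp(-\ell/4)\right).$$
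In particular $a>6/5$. With $b=\pi/(2a)$ we have $b-1=\eta/a\le5\eta/6$ and $(b+1)/2\le6/5$. Corollary \ref{usable} now gives
$$J(\gamma)\ge6b-\frac\ell2(b^2-1)=6-(b-1)\left(\frac{b+1}2\,\ell-6\right)\ge6-\eta\max(\ell-5,0).$$
Finally, the maximum of $e$ is $e(9)=4\exp(-9/4)<1/2$. \eproof

\subsection{Short compressible curves}
A simple closed geodesic of length $\ell$ on $X$ has an embedded {\em standard collar} $\Sigma_a/\ell\Z$ with $\cot a=\sinh(\ell/2)$. Disjoint geodesics have disjoint standard collars, and an essential loop of length less than $2\sinh^{-1}(1)$ lies in a standard collar. Estimates like the next one appear in \cite{CG}. We give a short proof of the version we need.

\begin{lemma}\label{tube}
There are universal constants $\epsilon_0,C>0$ such that if $\gamma$ is a simple compressible geodesic of length $\ell\le\epsilon_0$, then $|J(\gamma)-2\pi^2/\ell|\le C\ell$, and on the standard collar of $\gamma$
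$$\left\|\phi-\left(\frac12+\frac{2\pi^2}{\ell^2}\right)d\zeta^2\right\|\le C.$$
\end{lemma}

{\bf Proof:} The collar lifts homeomorphically to $\Omega$. In the coordinate $\theta=2\pi\zeta/\ell$ we get a univalent map $F$ on $\Sigma_\tau/2\pi\Z$ with $\tau=\pi^2/\ell+O(1)$, and the differential to be estimated is $(SF-1/2)d\theta^2$. Normalize $F$ so that $\infty$ lies in the component of the complement of its image at the lower end. Let $d=\tau-|\Im\theta|$ and $P=F''/F'$.

By Koebe's theorem $|P|\le4$ where $d\ge1$. Since $F(\R)$ is a positively oriented Jordan curve, $\langle P\rangle=i$. The Fourier series of $P$ then shows that $P-i$ and $P'$ are $O(e^{-d})$ where $d\ge2$. There $SF=P'-P^2/2=1/2+O(e^{-d})$. On the real axis this gives the estimate for $J(\gamma)$. As $\|d\theta^2\|=(2\pi\cos y/\ell)^2=O((1+d)^2)$, it also gives the pointwise bound where $d\ge2$. Where $d\le2$ the injectivity radius of $X$ is bounded below, so $\|\phi\|$ is bounded by \eqref{KM}, and the model differential is bounded as well. \eproof

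\subsection{Parabolics and cylinders}
The next two results apply Corollary \ref{usable} to long annuli that approximate one or two strips.

\begin{prop}\label{parabolic}
If $F\colon\Sigma_{\pi/2}\to\CC$ is univalent and $F(\zeta+\ell)=F(\zeta)+1$ for some $\ell>0$, then
$$\Re\int_0^\ell\left(SF+\tfrac12\right)dx>0.$$
\end{prop}

{\bf Proof:} For each $n\ge1$ the map $\exp(2\pi iF/n)$ is univalent on $\Sigma_{\pi/2}/n\ell\Z$, and its Schwarzian derivative is $SF+2\pi^2(F')^2/n^2$. By Corollary \ref{usable},
$$\Re\int_0^\ell\left(SF+\tfrac12\right)dx\ge\frac6n-\frac{2\pi^2}{n^2}\Re\int_0^\ell(F')^2dx.$$
The right side is positive for large $n$. \eproof

\begin{prop}\label{twostrips}
Let $g$ be a loxodromic M\"obius transformation, and let $F_1,F_2$ be univalent maps on $\Sigma_{\pi/2}$ with disjoint images such that $F_i(\zeta+\ell_i)=g(F_i(\zeta))$, where $\ell_i>0$. Then
$$\sum_{i=1}^2\Re\int_0^{\ell_i}\left(SF_i+\tfrac12\right)dx\ge0.$$
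\end{prop}

{\bf Proof:} Fix $a<\pi/2$ and $b=\pi/(2a)$. It is enough to show that
$$I=\sum_{i=1}^2\Re\int_0^{\ell_i}\left(SF_i+b^2/2\right)dx$$
is non-negative, and then let $a\to\pi/2$.

Assume that $g$ fixes $0$ and $\infty$. The strips $U_i=F_i(\Sigma_a)$ project to two essential annuli in the torus $\CC^*/\langle g\rangle$, with analytic boundaries and disjoint closures. The complement of $U_1\cup U_2$ in $\CC^*$ therefore consists of two closed $g$-invariant strips $\Lambda_+$ and $\Lambda_-$. In each choose a piecewise smooth quadrilateral that is a fundamental domain for $g$, and let $\Lambda^n_\pm$ be the union of its translates by $g^j$ for $|j|\le n$. The complement of $\Lambda_+^n\cup\Lambda_-^n$ in $\chat$ is an annulus. Let $G_n$ be a conformal map onto it from a cylinder $\Sigma_a/s_n\Z$, chosen so that the harmonic function $f_n=\Im G_n^{-1}$ extends continuously by $\pm a$ on $\Lambda^n_\pm$.

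Push forward $\Re(SG_n+b^2/2)\,dx$ to a signed measure $\nu_n$ on the curve $\{f_n=0\}$. By Corollary \ref{usable} its total mass is positive. The measure is determined locally by $f_n$, in a way that commutes with M\"obius transformations. Choose a continuous function $\chi$ of compact support in $\CC^*$ with $\sum_{j\in\Z}\chi\circ g^{-j}=1$, and let $I_{n,j}=\int\chi\circ g^{-j}\,d\nu_n$.

Take any sequence $|j_n|\le n$. A compact subset of $\CC^*$ meets the sets $g^{-j_n}\Lambda_\pm^n$ in only finitely many configurations, each with piecewise smooth boundary. So the bounded functions $f_n\circ g^{j_n}$ are locally equicontinuous, and a subsequence converges locally uniformly. The limit $f$ equals $\pm a$ on the limits of these sets, and it is harmonic and non-constant on each component of their complement. By Hurwitz's theorem it has no critical points there. The zero sets thus converge smoothly on compact sets, and the measures converge with them. It follows that the numbers $I_{n,j}$ with $|j|\le n$ are uniformly bounded. If moreover $n-|j_n|\to\infty$, then $f$ is a bounded harmonic function on $U_i$ with boundary values $\pm a$. Hence $f=\pm\Im F_i^{-1}$ on $U_i$ and $I_{n,j_n}\to I$.

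For $j_n=\pm n$ the same convergence holds in a neighborhood of the fixed point of $g$ beyond that end of $\Lambda^n_\pm$. So the sum of the $I_{n,j}$ over $|j|>n$ is bounded. The total mass of $\nu_n$ is therefore $2nI+o(n)$, and $I\ge0$. \eproof

\section{Proofs of the main theorems}

{\bf Proof of Theorem \ref{main}:} Locally on $\Teich(\del N)$ the function $m$ is the minimum of finitely many length functions. By Lemma \ref{derivative} and Proposition \ref{systole}, the locally Lipschitz function $m(t)=m(X_t)$ satisfies
$$m'\le-(6-e(m))\le-11/2$$
almost everywhere. In backward time $m$ increases, so the flow line is defined for all negative $t$. In forward time it is defined on a bounded interval $[0,T)$, and $m(t)\to0$ as $t\to T$, since otherwise it could be continued. Separating variables,
$$T\le\int_0^{m(0)}\frac{d\ell}{6-e(\ell)}\le\frac{m(0)}6+\frac1{33}\int_0^\infty e(\ell)\,d\ell=\frac{m(0)}6+\frac{16}{33}\exp(-5/4)<\frac{m(0)+1}6.$$

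For sharpness let $N=P\times[0,1]$ with $P$ a pair of pants. Let $X_0$ be the double of a hyperbolic pair of pants whose boundary curves $\beta_1,\beta_2,\beta_3$ have length $\epsilon$. The double of a seam is compressible, so $m(X_0)\le4\log(1/\epsilon)+O(1)$. Every compressible curve crosses some $\beta_i$, as the two halves of $\del N$ are $\pi_1$-injective in $N$. Fix $\sigma>3/2$. By the collar lemma and \eqref{KM} there is a $\delta>0$ such that $m\ge1$ and $\|\phi\|_\infty\le\sigma$ whenever all the $\beta_i$ have length at most $\delta$. While this holds the flow continues, and by Lemma \ref{derivative} the lengths of the $\beta_i$ are at most $\epsilon e^{\sigma t}$. Hence $T\ge\sigma^{-1}\log(\delta/\epsilon)$. Letting $\epsilon\to0$, a bound $T\le c\,m(X_0)+C$ forces $c\ge1/(4\sigma)$, and so $c\ge1/6$. \eproof

{\bf Proof of Theorem \ref{singularity}:} Decrease $\epsilon_0$ so that distinct simple geodesics of length at most $\epsilon_0$ are disjoint and so that $C\epsilon_0^2<\pi^2$ in Lemma \ref{tube}. By that lemma, a simple compressible curve of length $\ell\le\epsilon_0$ satisfies
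\begin{equation}\label{neck}
\frac{d}{dt}\ell^2=-4\pi^2+O(\ell^2)<0.
\end{equation}
So once such a curve has length at most $\epsilon_0$ it stays that short. The curves that ever do so are therefore disjoint, and there are finitely many. Let $\gamma_1,\dots,\gamma_k$ be those whose lengths $\ell_i$ tend to zero. By Theorem \ref{main}, $k\ge1$, and by Dehn's lemma they bound disjoint disks. Integrating \eqref{neck} gives $\ell_i\sim2\pi\sqrt{T-t}$.

All other simple compressible curves have length bounded below on $[0,T)$. A short essential loop in $\Omega$ projects into the standard collar of a simple geodesic, which is compressible because $\Gamma$ is torsion free. Thus the injectivity radius of $\Omega$ is bounded below outside the lifts of the collars of the $\gamma_i$, and by \eqref{KM}, $\|\phi\|$ is uniformly bounded outside these collars. The integral of $\|d\zeta^2\|^2$ over the collar of $\gamma_i$ is asymptotic to $\pi\ell_i/2$, so Lemma \ref{tube} gives
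$$\|\phi\|_2^2\sim\sum_{i=1}^k\frac{2\pi^5}{\ell_i^3}\sim\frac{k\pi^2}{4(T-t)^{3/2}}.$$
The asymptotic formula for $V_R$ follows from \eqref{dissipation}. The Weil-Petersson speed $\|\phi\|_2$ is integrable, so $X_t$ converges in the completion. By Masur \cite{Mas} the limit $X_T$ is a noded surface, with nodes at the curves whose lengths tend to zero. If $\beta$ were such a curve other than the $\gamma_i$, it would be disjoint from their collars for $t$ near $T$. By Lemma \ref{derivative} the derivative of $\log\ell_\beta$ would then be bounded, which is impossible as $T$ is finite.

Now let $M'_t$ be the cover of $M_t$ corresponding to $N'$. Each cutting disk in $\del N'$ lifts to a disk in $\Hs\cup\Omega$. The side of this disk facing away from the lift of $N'$ meets $\chat$ in a Jordan domain that is disjoint from its translates under $\pi_1(N')$. So $M_t'$ is a convex co-compact structure on $N'$, and its conformal boundary $Y_t$ is obtained by attaching disks to the corresponding components of $X_t-\bigcup\gamma_i$. Let $Y$ be the corresponding part of $X_T$ with its punctures filled in. By the Ahlfors-Bers parameterization it remains to show that $Y_t\to Y$ in $\Teich(\del N')$.

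Since $X_t\to X_T$, the complements in $Y$ of smaller and smaller disks about the punctures embed in $Y_t$, by maps that respect the markings and whose Beltrami coefficients tend to zero smoothly on compact sets. Let $D\subset Y$ be a fixed coordinate disk centered at a puncture. The image of $\del D$ bounds a disk in $Y_t$, which we identify conformally with the unit disk so that $0$ lies in the attached disk. We obtain embeddings of an exhaustion of $D-\{0\}$ into the punctured unit disk that preserve the outer circle. Every sequence of them has a subsequence converging smoothly on compact sets to a conformal embedding of $D-\{0\}$, and this extends over $0$. Interpolating with the limit along a fixed circle in each such $D$ gives homeomorphisms $Y\to Y_t$ whose dilatations tend to $1$. \eproof

{\bf Proof of Corollary \ref{surgery}:} As long as some piece has compressible boundary, Theorem \ref{main} gives another surgery in finite time. The punctured components of $X_T$ have the same total Euler characteristic as $X_t$. Each component with a puncture is either discarded or has its punctures filled in, and the boundary components of the pieces that are kept have genus at least two. So each surgery lowers $|\chi|$ of the boundary by at least $2$. At every stage $\pi_1(N)$ is the free product of a free group and the fundamental groups of the pieces. A piece with incompressible boundary has freely indecomposable fundamental group, which gives the remaining claims. \eproof

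{\bf Proof of Corollary \ref{product}:} By Theorem \ref{main}, $m$ maps each flow line homeomorphically onto $(0,\infty)$. Since it is strictly monotone, the time at which a flow line reaches a given level depends continuously on the initial point and the level. Send $X$ to the pair consisting of the point of its flow line at level $L$ and the number $m(X)$. This is a homeomorphism, and $\Teich(\del N)$ is contractible. \eproof

{\bf Proof of Theorem \ref{cylinders}:} Lift the annulus to a strip in $\Hs\cup\Omega$ invariant under an element $g\in\Gamma$. Its two sides lie in $g$-invariant components of $\Omega$. These are simply connected because $\del N$ is incompressible, and distinct because the annulus is essential. The maps $F$ associated with the two lifted geodesics thus satisfy the hypotheses of Proposition \ref{twostrips}. Hence $J(\alpha)+J(\beta)\ge0$, and we apply Lemma \ref{derivative}. \eproof

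{\bf Proof of Theorem \ref{short}:} We claim that there are $c,\delta_0>0$, depending only on $\epsilon$ and $B$, such that $J(\gamma)\ge c$ whenever $\del N$ is incompressible, $\ell_\gamma(X)\in[\epsilon,B]$, and $\gamma$ has length at most $\delta_0$ in $M$.

If not, there are univalent maps $F_n$ on $\Sigma_{\pi/2}$ and M\"obius transformations $g_n$ with $F_n(\zeta+\ell_n)=g_n(F_n(\zeta))$, such that $\ell_n\to\ell\in[\epsilon,B]$, the translation lengths of the $g_n$ tend to zero, and the periods are at most $1/n$. Normalize the 2-jets of the $F_n$ at $0$. By Nehari's theorem a subsequence converges to a univalent map $F$, and then $g_n\to g$ with $F(\zeta+\ell)=g(F(\zeta))$. The transformation $g$ has translation length zero, and its powers act freely and properly discontinuously on the image of $F$. So it is parabolic, with fixed point outside the image, and we may take it to be $w\mapsto w+1$. The period of $F$ is at most zero, contradicting Proposition \ref{parabolic}.

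Since $\|\phi\|_\infty\le3/2$, the groups at times $0$ and $t$ are conjugate by an $e^{3t}$-quasiconformal map. Such a conjugacy multiplies translation lengths by at most $e^{3t}$. Let $t_0=B/c$ and $\delta=e^{-3t_0}\delta_0$. Then $\gamma$ has length at most $\delta_0$ in $M_t$ for $t\in[0,t_0]$. By the claim and Lemma \ref{derivative}, $\ell_\gamma(X_t)$ decreases at rate at least $c$ until it reaches $\epsilon$, and this happens by time $t_0$. \eproof

\end{document}
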